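\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\sC{{\cal C}}
\def\sL{{\cal L}}
\def\1{{\bf 1}}
\def\eps{\varepsilon}
\def\Lip{\mathrm{Lip}\,}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$ \bigskip}}

\begin{document}

\title{\Large\bf Optimal interior regularity for the fractional $p$-Laplacian with $p\ge 2/(1-s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weak solutions of $(-\Delta_p)^su=f$ for $p\ge 2/(1-s)$. In this range the known
H\"older estimates stop at the exponent $sp/(p-2)\le 1$, even for $f=0$. We prove that $u$ is as
regular as $f$, up to and including the order $p-1$. In particular, fractional $p$-harmonic
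functions have H\"older continuous gradients, and they are $C^\infty$ if $p$ is an even integer.
For every other $p$ the order $p-1$ is optimal. Together with a theorem of Giovagnoli, Jesus and
Silvestre, this gives interior $C^{1,\alpha}$ regularity for all $p\ge2$ and $0<s<1$.
\end{abstract}

\noindent{\bf AMS 2020 Mathematics Subject Classification}: Primary 35B65, 35R11,
Secondary 35J92, 47G20.

\noindent{\bf Keywords and phrases:} fractional $p$-Laplacian, nonlocal operators,
gradient regularity, Schauder estimates, operators of order zero

\section{Introduction}\label{S:intro}

One of the first questions about a degenerate variational problem is whether its minimizers have
a continuous gradient. For the $p$-Dirichlet integral with $p>2$, Ural'tseva \cite{U} showed that
the gradient is H\"older continuous. Not much more is true: already in the plane, $p$-harmonic
functions need not be twice differentiable at their critical points (see \cite{IM}).

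Replacing the $p$-Dirichlet integral by the Gagliardo seminorm of $W^{s,p}$ leads to the fractional
$p$-Laplacian $(-\Delta_p)^s$. Solutions of $(-\Delta_p)^su=0$ are called $(s,p)$-harmonic.
Di Castro, Kuusi and Palatucci \cite{DKP} proved that they are H\"older continuous with a small
exponent, and Lindgren \cite{L} obtained such an estimate for viscosity solutions. Whether they
are $C^{1,\alpha}$ has since been a central question on this operator. For $p\ge2$, Brasco,
Lindgren and Schikorra \cite{BLS} reached every H\"older exponent below $\min\{1,sp/(p-1)\}$.
B\"ogelein, Duzaar, Liao, Molica Bisci and Servadei \cite{BDLMS} improved this to
$\min\{1,sp/(p-2)\}$; see \cite{DKLN} for related differentiability results. Biswas and Topp
\cite{BT} proved Lipschitz continuity for $sp>p-1$. Biswas and Sen \cite{BS} extended it to
$sp>p-2$ and treated H\"older continuous right-hand sides. Finally, Giovagnoli, Jesus and
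Silvestre \cite{GJS} proved $C^{1,\alpha}$ regularity for $2\le p<2/(1-s)$, that is, for $p\ge 2$
and $sp>p-2$.

If $sp\le p-2$, none of these results goes beyond the exponent $sp/(p-2)$. To our knowledge, even
the Lipschitz continuity of $(s,p)$-harmonic functions has been open in this range. The reason is
that the linearized operator has order $sp-(p-2)$, which is then zero or negative.

We need some notation. We write $a\wedge b:=\min\{a,b\}$ and $a_+:=\max\{a,0\}$. The open ball of
center $x\in\R^d$ and radius $r$ is $B(x,r)$, and $B_r:=B(0,r)$. Increments are denoted by
$\delta_hv(x):=v(x+h)-v(x)$. If $a=n+b$ with an integer $n\ge0$ and $0<b\le1$, we put
$\sC^a:=C^{n,b}$ and denote its norm on a set $E$ by $\|\cdot\|_{a;E}$. Thus $\sC^1$ is the space
of Lipschitz functions and $\sC^2=C^{1,1}$. The supremum norm is $\|\cdot\|_0$. Let
$$
J(t):=|t|^{p-2}t,\qquad k(y):=|y|^{-d-sp},\qquad \varpi(z):=(1+|z|)^{-d-sp}.
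$$
The equation is
\begin{equation}\label{e:main}
(-\Delta_p)^su(x):=-\,\mathrm{p.v.}\int_{\R^d}J(\delta_yu(x))\,k(y)\,dy=f(x),
\end{equation}
and our aim is to find the interior regularity of its solutions when
\begin{equation}\label{e:range}
p>2,\qquad 0<sp\le p-2 .
\end{equation}

Our main theorem is stated for weak solutions, which are defined in Section \ref{S:prelim}.

\begin{thm}\label{thm1}
Assume \eqref{e:range}. Let $0<\mu\le p-1$; if $p$ is an even integer, let $\mu>0$ be arbitrary.
If $u$ is a weak solution of \eqref{e:main} in an open set $D\subset\R^d$ and
$f\in\sC^\mu_{loc}(D)$, then $u\in\sC^\mu_{loc}(D)$.

Moreover, if $D=B_2$ and
\begin{align}
&\|u\|_{L^\infty(B_2)}+\int_{\R^d}|u|^{p-1}\varpi\,dz+\|f\|_{\mu;B_2}\le M,\label{e:M}\\
&\inf_{t\in\R}\int_{\R^d}|u-t|^{p-2}\varpi\,dz\ge m>0,\label{e:m}
\end{align}
then $\|u\|_{\mu;B_{1/2}}\le C$, where $C$ depends only on $d,s,p,\mu,M$ and $m$.
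\end{thm}

The infimum in \eqref{e:m} is positive unless $u$ is constant in $\R^d$.

Under \eqref{e:range}, $(s,p)$-harmonic functions therefore belong to $\sC^{p-1}_{loc}$, and they
are $C^\infty$ for even $p$. This holds across critical points, in contrast with the local
$p$-Laplacian. Since \cite{GJS} covers the complementary range, {\it $(s,p)$-harmonic functions are
locally $C^{1,\alpha}$ for all $p\ge2$ and $0<s<1$.} We do not treat $p<2$.

Theorem \ref{thm1} is sharp in two respects. If $p$ is not an even integer, there is a bounded
$(s,p)$-harmonic function which is in no $\sC^\theta_{loc}$ with $\theta>p-1$
(Theorem \ref{t:sharp}). If $\mu>sp/(p-2)$, the constant $C$ must depend on $m$
(Proposition \ref{p:m}). The second example has $f\ne0$, and we do not decide whether this
dependence can be removed for $f=0$.

Proposition \ref{p:m} shows that Theorem \ref{thm1} cannot come from a scale invariant estimate.
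We use instead the idea of Bae's paper \cite{B} on fully nonlinear equations, which builds on the
method of Silvestre \cite{S06}. One adds a bump function to the solution and, at a maximum point,
compares the cost of the bump with the gain from the jumps. In \cite{B} this comparison is made
directly at each radius, so that the kernel needs no scaling property. We apply it to increments
of $u$, and we take the cost and the gain from different scales. The jumps shorter than $r$ act
on the bump at a cost which tends to zero with $r$. The longer jumps produce a term of order zero
with the good sign, whose coefficient is at least $m/2$ for all small $r$, also at critical points
of $u$. Hence the gain wins for small $r$, although we have no lower bound for the linearized
kernel near the diagonal.

Two further ideas come from earlier work. Moving the increment from the solution onto the kernel
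in the long jumps goes back to Caffarelli and Silvestre \cite{CS09}, and it is used for
\eqref{e:main} in \cite{BDLMS} to bound the tails. What matters here is the sign of the resulting
term. In the borderline case $sp=p-2$ the linearized operator has order zero, and our proof that
$\nabla u$ is continuous is in the spirit of the work of Kassmann and Mimica \cite{KM} on such
operators.

Section \ref{S:prelim} collects the known results that we use. Theorem \ref{thm1} is proved in
Section \ref{S:proof}, and Section \ref{S:ex} contains the examples.

In the whole paper $d\ge1$ and \eqref{e:range} holds. The letter $C$ stands for constants which may
change from line to line. In Section \ref{S:proof} they depend only on $d,s,p,\mu,M,m$ and on the
radius $R$ and the exponents fixed in the statement at hand. They never depend on the splitting
radius $r$ or on the increments $h,y,z$.

\section{Preliminaries: Weak solutions and H\"older spaces}\label{S:prelim}

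We use the notion of local weak solution in \cite{BLS}.

\begin{defn}
Let $f\in L^\infty_{loc}(D)$. A function $u\in W^{s,p}_{loc}(D)$ with
$\int_{\R^d}|u|^{p-1}\varpi\,dz<\infty$ is a weak solution of \eqref{e:main} in $D$ if
$$
\frac12\int_{\R^d}\int_{\R^d}J(\delta_yu(x))\,\delta_y\phi(x)\,k(y)\,dy\,dx=\int_Df\phi\,dx
$$
for every $\phi\in W^{s,p}(\R^d)$ with compact support in $D$.
\end{defn}

The following is the only regularity result for \eqref{e:main} on which our proofs rely.

\begin{thm}[{\cite{BLS}}]\label{t:BLS}
Let $0<\gamma<1\wedge\frac{sp}{p-1}$ and $f\in L^\infty_{loc}(D)$. Every weak solution of
\eqref{e:main} in $D$ is locally bounded and has a representative in $\sC^\gamma_{loc}(D)$. If
$D=B_2$ and \eqref{e:M} holds, then $\|u\|_{\gamma;B_1}\le C(d,s,p,\gamma,M)$.
\end{thm}

We always work with this representative. If $u$ is locally Lipschitz in $D$, then the integral in
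\eqref{e:main} converges absolutely, because $sp<p-1$, and it is continuous in $x$. In that case
\eqref{e:main} holds at every point of $D$.

On bounded convex domains $\sC^a$ is an algebra, and we have the interpolation and composition
inequalities (see \cite[Appendix A]{H})
\begin{align}
\|v\|_b&\le C\|v\|_0^{1-b/a}\|v\|_a^{b/a},&&0\le b\le a,\label{e:interp}\\
\|\Psi\circ Z\|_a&\le C\|\Psi\|_a\left(1+\|Z\|_1^a+\|Z\|_a\right),&&a\ge1.\label{e:comp}
\end{align}
The function $J$ belongs to $\sC^{p-1}_{loc}(\R)$, and it is a polynomial if $p$ is even. So
$J\in\sC^\mu_{loc}(\R)$ for every $\mu$ in Theorem \ref{thm1}. Applying \eqref{e:interp} and
\eqref{e:comp} to $v/\|v\|_0$ we get
\begin{equation}\label{e:tame}
\|J(v)\|_{p-1}\le C\|v\|_0^{p-2}\|v\|_{p-1}.
\end{equation}

We also need two classical facts. The first is \cite[Chapter V, \S4]{St}, applied to $V$ times a
cut-off function. The second is \cite[Lemma 6.1]{G}.

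\begin{lemma}\label{l:second}
Let $0<\alpha<1$ and $\|V\|_{1;B_{R+2\ell}}\le E$. If $|\delta_z^2V(x)|\le E|z|^{1+\alpha}$ for
$x\in B_R$ and $|z|\le\ell$, then $\|V\|_{1+\alpha;B_\rho}\le C(d,\alpha,\ell,\rho,R)E$ for every
$\rho<R$.
\end{lemma}

\begin{lemma}\label{l:iter}
Let $q>0$ and let $S\ge0$ be a bounded function on $[R,R']$. If
$S(\rho)\le\frac12S(\rho')+E(\rho'-\rho)^{-q}$ whenever $R\le\rho<\rho'\le R'$, then
$S(R)\le C(q)E(R'-R)^{-q}$.
\end{lemma}

\section{The proof of Theorem \ref{thm1}}\label{S:proof}

Until the last paragraph of this section, $u$ is a weak solution in $B_2$ satisfying \eqref{e:M}
and \eqref{e:m}. We fix $\gamma<sp/(p-1)$ so close to $sp/(p-1)$ that
$$
\kappa:=1+\gamma(p-2)-sp\in(0,1).
$$
This is possible since $\kappa\to1-sp/(p-1)\in(0,1)$ as $\gamma\to sp/(p-1)$.

We begin by separating short and long jumps. Fix a radial function $\chi\in C_c^\infty(B_1)$ with
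$0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0<r\le1$ put
$$
k_r(y):=k(y)\chi(y/r),\qquad \bar k_r:=k-k_r,\qquad j_r(y):=|y|^{p-2}k_r(y).
$$
Then, using \eqref{e:range} for the first inequality,
\begin{equation}\label{e:kernels}
j_r(y)\le|y|^{-d}\1_{\{|y|<r\}},\qquad |\nabla^i\bar k_r(y)|\le C_i(r+|y|)^{-d-sp-i},\quad i\ge0.
\end{equation}
On $\Sigma:=B_1\times[-M,M]$ define
$$
F_r(x,t):=f(x)+\int_{\R^d}J(u(z)-t)\,\bar k_r(z-x)\,dz .
$$
Equation \eqref{e:main} becomes
\begin{equation}\label{e:split}
\int_{\R^d}J(\delta_yu(x))\,k_r(y)\,dy+F_r(x,u(x))=0\qquad\text{in }B_1 .
\end{equation}
At first this holds in the weak sense, that is,
$\frac12\iint J(\delta_yu)\,\delta_y\phi\,k_r\,dy\,dx=\int F_r(x,u)\phi\,dx$.

\begin{lemma}\label{l:F}
Let $c_0:=m/2$ and $N:=d+sp+\mu+1$. There is $r_0\in(0,1]$, depending only on $d,p,M,m$, such that
for $0<r\le r_0$,
\begin{equation}\label{e:F}
\|F_r\|_{\mu;\Sigma}\le Cr^{-N}\qquad\text{and}\qquad c_0\le-\partial_tF_r\le Cr^{-N}
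\quad\text{on }\Sigma .
\end{equation}
\end{lemma}

\pf For $x\in B_1$ we have $r+|z-x|\ge r(1+|z|)/2$. So \eqref{e:kernels} gives
$\|\bar k_r(z-\cdot)\|_{\mu;B_1}\le Cr^{-N}\varpi(z)$. The norms of $t\mapsto J(u(z)-t)$ in
$\sC^\mu([-M,M])$ and in $\sC^1([-M,M])$ are at most $C(1+|u(z)|)^{p-1}$. Integrating in $z$ and
using \eqref{e:M} we obtain both upper bounds. Since $|z-x|\le1+|z|$ and $B(x,r)\subset B_2$,
$$
-\partial_tF_r(x,t)=(p-1)\int_{\R^d}|u(z)-t|^{p-2}\bar k_r(z-x)\,dz
\ge\int_{|z-x|\ge r}|u(z)-t|^{p-2}\varpi(z)\,dz .
$$
By \eqref{e:m} the right side is at least $m-(2M)^{p-2}|B_r|$, which is at least $m/2$ for small
$r$. \qed

We say that $(\mathrm P_a)$ holds if $\|u\|_{a;B_R}\le C$ for every $R<1$. Theorem \ref{t:BLS}
gives $(\mathrm P_\gamma)$, and our goal is $(\mathrm P_\mu)$. In each step we fix $R\in(0,1)$ and
put
$$
R':=\frac{1+R}{2},\qquad R'':=\frac{3+R}4,\qquad r_1:=r_0\wedge\frac{1-R}{20}.
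$$
The radius $r$ and the lengths of all increments will be at most $r_1$. A point of $B_{R'}$ moved
by up to five increments stays in $B_{R''}$, where the bounds from the previous step are available.

The increments of $u$ and of its derivatives will solve equations of the form
\begin{equation}\label{e:lin}
\sL W-cW=H\quad\text{in }B_{R'},\qquad \sL W(x):=\int_{\R^d}\delta_yW(x)\,A(x,y)\,dy .
\end{equation}
Here $W$ is continuous on $\overline{B_{R'+r_1}}$, the functions $c$ and $H$ are bounded, and
\begin{equation}\label{e:adm}
A\ge0,\qquad A(x,y)=0\ \text{ for }|y|\ge r,\qquad
\int_{\R^d}|y|A(x,y)\,dy\le\Lambda r^\kappa,\qquad c\ge c_0 .
\end{equation}
We allow two meanings of \eqref{e:lin}. In the {\it pointwise sense}, the integral converges
absolutely and the equation holds at every point. In the {\it weak sense}, $A(x,y)=A(x+y,-y)$,
$W\in W^{s,p}(B_{R'+r_1})$, and
$$
-\frac12\iint\delta_yW\,\delta_y\phi\,A\,dy\,dx=\int(cW+H)\phi\,dx
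$$
with absolutely convergent integrals, for all $\phi\in W^{s,p}(\R^d)$ with compact support in
$B_{R'}$.

The next lemma compares the cost of a bump with the gain $c_0$.

\begin{lemma}\label{l:bump}
Let $\Lambda>0$ and $\eps_0:=r_1\wedge(c_0/(8\Lambda))^{1/\kappa}$.
\begin{itemize}
\item[(i)] Let $R\le\rho<\rho'\le R'$, $0<\eps\le\eps_0$ and $r=\eps(\rho'-\rho)^{1/\kappa}$. If
\eqref{e:lin} holds in either sense, together with \eqref{e:adm}, then
\begin{equation}\label{e:bump}
\sup_{B_\rho}|W|\le\frac14\sup_{B_{\rho'}}|W|+\frac1{c_0}\sup_{B_{\rho'}}|H| .
\end{equation}
\item[(ii)] Suppose that for every $r\in(0,r_1]$ the same function $W$ solves such an equation,
with $A,c,H$ depending on $r$ and $|H|\le Er^{-N}$. Then $\sup_{B_R}|W|\le CE$, where $C$ depends
also on $\Lambda$.
\end{itemize}
\end{lemma}

\pf (i) Let $S:=\sup_{B_{\rho'}}|W|$ and let $\lambda$ be the right side of \eqref{e:bump}. Take a
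function $0\le b\le1$ with Lipschitz constant $2/(\rho'-\rho)$ which equals $1$ on $B_\rho$ and
vanishes outside $B_{(\rho+\rho')/2}$. Put
$$
\psi:=\lambda+S(1-b),\qquad \phi:=(W-\psi)_+\1_{B_{\rho'}} .
$$
The function $\phi$ is continuous and vanishes outside $B_{(\rho+\rho')/2}$. Since
$r\le(\rho'-\rho)/2$, we have $B(x,r)\subset B_{\rho'}$ whenever $\phi(x)>0$. By \eqref{e:adm},
$$
|\sL\psi|\le\frac{2S}{\rho'-\rho}\,\Lambda r^\kappa=2S\Lambda\eps^\kappa\le\frac{c_0S}4 .
$$
Where $\phi>0$ we have $W>\lambda\ge0$, and therefore
\begin{equation}\label{e:gain}
cW+H-\sL\psi>c_0\lambda-\sup_{B_{\rho'}}|H|-\frac{c_0S}4=0 .
\end{equation}
Suppose that $\phi\not\equiv0$. In the pointwise case, at a maximum point of $\phi$ we have
$cW+H-\sL\psi=\sL(W-\psi)\le0$, which contradicts \eqref{e:gain}. In the weak case $\phi$ is a test
function, and the symmetry of $A$ gives
$$
\int(cW+H-\sL\psi)\,\phi\,dx=-\frac12\iint\delta_y(W-\psi)\,\delta_y\phi\,A\,dy\,dx\le0 .
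$$
Indeed, both $x$ and $x+y$ lie in $B_{\rho'}$ wherever the last integrand is nonzero, and
$t\mapsto t_+$ is non-decreasing. This again contradicts \eqref{e:gain}. Hence $\phi\equiv0$ and
$W\le\lambda$ in $B_\rho$. The same argument applies to $-W$.

(ii) Apply (i) with $\eps=\eps_0$, and then Lemma \ref{l:iter} with $q=N/\kappa$. \qed

The first application already passes the exponent $sp/(p-2)$.

\begin{lemma}\label{l:lip}
$(\mathrm P_{\mu\wedge1})$ holds.
\end{lemma}

\pf Let $0<|h|\le r_1$, $W:=\delta_hu$ and $u_\tau:=u+\tau\delta_hu$ for $0\le\tau\le1$. We
subtract the weak form of \eqref{e:split} with the test function $\phi$ from the one with
$\phi(\cdot-h)$. This shows that $W$ solves \eqref{e:lin} in the weak sense, with
\begin{equation}\label{e:AcH}
\begin{split}
A(x,y)&=k_r(y)\int_0^1J'(\delta_yu_\tau(x))\,d\tau,\qquad
c(x)=-\int_0^1\partial_tF_r(x,u_\tau(x))\,d\tau,\\
H(x)&=F_r(x,u(x+h))-F_r(x+h,u(x+h)).
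\end{split}
\end{equation}
The kernel $A$ is symmetric because $J'$ and $k_r$ are even. By $(\mathrm P_\gamma)$ we have
$A(x,y)\le C|y|^{\gamma(p-2)-d-sp}$, so that $\int|y|A\,dy\le Cr^\kappa$. Lemma \ref{l:F} gives
$c\ge c_0$ and $|H|\le C|h|^{\mu\wedge1}r^{-N}$. By Lemma \ref{l:bump}(ii),
$|\delta_hu|\le C|h|^{\mu\wedge1}$ in $B_R$. \qed

In Lemmas \ref{l:Fsharp}--\ref{l:higher} we assume that $\mu>1$, and we put
$\beta:=1\wedge(\mu-1)$. Let $L\ge1$ be the bound given by Lemma \ref{l:lip} for the Lipschitz
constant of $u$ in $B_{R''}$. Now \eqref{e:split} holds pointwise. The difference quotient
$w:=\delta_hu/|h|$ satisfies $|w|\le L$ and, in the pointwise sense,
\begin{equation}\label{e:w}
\sL w-cw=\widetilde H,\qquad
\widetilde H(x):=-\int_0^1\frac h{|h|}\cdot\nabla_xF_r(x+\tau h,u(x+h))\,d\tau,
\end{equation}
with $A$ and $c$ as in \eqref{e:AcH}. By the homogeneity of $J'$ and \eqref{e:kernels},
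\begin{equation}\label{e:A}
A(x,y)=j_r(y)\int_0^1J'\left(\frac{\delta_yu_\tau(x)}{|y|}\right)d\tau\le C|y|^{-d}\1_{\{|y|<r\}} .
\end{equation}

Near the graph of $u$ the first bound in \eqref{e:F} can be improved. We write $DF_r$ for the
gradient of $F_r$ in $(x,t)$, and $[\,\cdot\,]_\beta$ for the $\beta$-H\"older seminorm.

\begin{lemma}\label{l:Fsharp}
Let $x_0\in B_R$, $0<r\le r_1$ and
$U:=\{(x,t)\in\Sigma:|x-x_0|\le r/4,\ |t-u(x_0)|\le Lr\}$. Then
$[DF_r]_{\beta;U}\le Cr^{-\beta}$.
\end{lemma}

\pf Put $\Phi_z(x,t):=J(u(z)-t)\bar k_r(z-x)$ and $\ell:=|z-x_0|$. If $\ell<r/4$, then $\Phi_z=0$
on $U$. In general $r+|z-x|\ge\ell$ on $U$, so
$|\nabla^i\bar k_r(z-x)|\le C\ell^{-d-sp-i}$ by \eqref{e:kernels}.

If $r/4\le\ell\le2r_1$, then $|u(z)-t|\le5L\ell$ on $U$. In the variables $(x-x_0)/\ell$ and
$(t-u(x_0))/\ell$, the function $\Phi_z$ is therefore $\ell^{p-1-d-sp}$ times a function with
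$\sC^{1+\beta}$ norm at most $C$. Using \eqref{e:range} we get
$$
[D\Phi_z]_{\beta;U}\le C\ell^{p-2-sp-d-\beta}\le C\ell^{-d-\beta}.
$$
The integral of this over $\ell\ge r/4$ is at most $Cr^{-\beta}$. If $\ell>2r_1$, then
$[D\Phi_z]_{\beta;U}\le C(1+|u(z)|)^{p-1}\varpi(z)$. By \eqref{e:M}, this region and the term $f$
contribute at most $C$. \qed

Next we prove a growth lemma for $w$. Here a bump is added near a maximum of $w$ and subtracted
near a minimum, and the two resulting inequalities are compared.

\begin{lemma}\label{l:C1}
The function $u$ is continuously differentiable in $B_1$. In $B_R$, its gradient has a modulus of
continuity which depends only on $d,s,p,\mu,M,m$ and $R$.
\end{lemma}

\pf Fix $x_0\in B_R$ and an integer $K\ge16$. Put $\rho_i:=2r_1(2K)^{-i}$ and $\eta:=2L/K$, and let
$0<|h|\le\rho_K$. Denote by $o(\rho)$ the oscillation of $w$ over $\overline{B(x_0,\rho)}$. Since
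$0\le o\le2L$, there is $i\in\{0,\dots,K-1\}$ with $o(\rho_i)-o(\rho_{i+1})\le\eta$. We put
$\rho:=\rho_{i+1}$ and use \eqref{e:w} with $r:=K\rho=\rho_i/2$. By the choice of $i$,
$$
\sup_{B(x_0,2r)}w\le\sup_{B(x_0,\rho)}w+\eta,\qquad
\inf_{B(x_0,2r)}w\ge\inf_{B(x_0,\rho)}w-\eta .
$$

Let $b(x):=1\wedge(2-|x-x_0|/\rho)_+$, and let $x_1$ be a maximum point of $w+2\eta b$ in
$\overline{B(x_0,2r)}$. The maximum is at least $\sup_{B(x_0,\rho)}w+2\eta$. Hence $b(x_1)>0$, that
is, $x_1\in B(x_0,2\rho)$, and $w(x_1)\ge\sup_{B(x_0,\rho)}w$. For $|y|<r$ we have
$\delta_yw(x_1)\le2\eta\,(1\wedge(|y|/\rho))$. So \eqref{e:w} and \eqref{e:A} give
$$
c(x_1)w(x_1)+\widetilde H(x_1)\le C\eta\int_{|y|<r}\left(1\wedge\frac{|y|}\rho\right)\frac{dy}{|y|^d}
\le C\eta\log K .
$$
In the same way, a minimum point $x_2$ of $w-2\eta b$ lies in $B(x_0,2\rho)$ and satisfies
$$
w(x_2)\le\inf_{B(x_0,\rho)}w,\qquad c(x_2)w(x_2)+\widetilde H(x_2)\ge-C\eta\log K .
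$$

Since $3\rho\le r/4$, the points at which $DF_r$ is evaluated in $c(x_1)$, $c(x_2)$,
$\widetilde H(x_1)$ and $\widetilde H(x_2)$ belong to the set $U$ of Lemma \ref{l:Fsharp}. For each
$\tau$, the points corresponding to $x_1$ and $x_2$ are at distance at most $C\rho$. Thus
$$
|c(x_1)-c(x_2)|+|\widetilde H(x_1)-\widetilde H(x_2)|\le C(\rho/r)^\beta=CK^{-\beta}.
$$
Subtracting the inequality at $x_2$ from the one at $x_1$ and using $|w|\le L$, we find
$$
c_0\,o(\rho_K)\le c(x_1)\big(w(x_1)-w(x_2)\big)\le C\left(\frac{\log K}K+K^{-\beta}\right).
$$

Now take $h=te$ with a unit vector $e$ and let $t\downarrow0$. Then $w\to\partial_eu$ almost
everywhere. So the essential oscillation of $\partial_eu$ in $B(x_0,\rho_K)$ is at most
$C(K^{-1}\log K+K^{-\beta})$. Since $K$ is arbitrary and $\rho_K$ does not depend on $x_0$, the
lemma follows. \qed

\begin{lemma}\label{l:C1a}
$(\mathrm P_{1+\alpha})$ holds for every $\alpha\in(0,\beta)$.
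\end{lemma}

\pf Let $\omega$ be the modulus of continuity of $\nabla u$ in $B_{R''}$ given by
Lemma \ref{l:C1}. Let $r_2\in(0,r_1]$, to be chosen. For fixed $h$ and $R\le\rho\le R'$ put
$$
S(\rho):=\sup\left\{|z|^{-\alpha}|\delta_zw(x)|:\ x\in B_\rho,\ 0<|z|\le r_2\right\}.
$$
This function is bounded because $w$ is Lipschitz. Let $|z|\le r_2$ and $r\le r_2$. By \eqref{e:w},
$W:=\delta_zw$ solves \eqref{e:lin} pointwise, with the kernel $A(x+z,y)$, the coefficient
$c(x+z)$ and the right side
$$
H(x)=\delta_z\widetilde H(x)+w(x)\,\delta_zc(x)
-\int_{\R^d}\big(A(x+z,y)-A(x,y)\big)\,\delta_yw(x)\,dy .
$$
Condition \eqref{e:adm} follows from \eqref{e:A}. By Lemma \ref{l:F}, the first two terms of $H$
are bounded by $Cr^{-N}|z|^\beta$. For the third term note that
$|\delta_z\delta_yu_\tau|\le\omega(r_2)(|y|\wedge|z|)$. Since $J'$ is locally $\beta$-H\"older
continuous, the formula in \eqref{e:A} gives
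$$
|A(x+z,y)-A(x,y)|\le C\omega(r_2)^\beta\left(1\wedge\frac{|z|}{|y|}\right)^\beta|y|^{-d}\1_{\{|y|<r\}}.
$$
For $x\in B_{\rho'}$ and $|y|<r$ we have $|\delta_yw(x)|\le S(\rho')|y|^\alpha$. Since
$0<\alpha<\beta$, integration in $y$ yields
$$
\sup_{B_{\rho'}}|H|\le\left(Cr^{-N}+C_1\omega(r_2)^\beta S(\rho')\right)|z|^\alpha,
$$
where $C_1$ does not depend on $r_2$. Choose $r_2$ so that $C_1\omega(r_2)^\beta\le c_0/4$. We apply
Lemma \ref{l:bump}(i) with $\eps=\eps_0\wedge r_2$, divide by $|z|^\alpha$ and take the supremum in
$z$. The result is
$$
S(\rho)\le\tfrac12S(\rho')+C(\rho'-\rho)^{-N/\kappa},\qquad R\le\rho<\rho'\le R' .
$$
By Lemma \ref{l:iter}, $S(R)\le C$ uniformly in $h$. Letting $h\to0$ finishes the proof. \qed

We can now differentiate the equation. The two parts of the next lemma will be used alternately.

\begin{lemma}\label{l:higher}
Let $n$ be an integer with $1\le n<\mu$.
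\begin{itemize}
\item[(i)] Suppose that $(\mathrm P_{n+\alpha})$ holds for some $\alpha\in(0,1)$, where
$\alpha>\beta/(1+\beta)$ in case $n=1$. Then $(\mathrm P_{\mu\wedge(n+1)})$ holds.
\item[(ii)] Suppose that $n+1<\mu$ and that $(\mathrm P_{n+1})$ holds. Then
$(\mathrm P_{n+1+\alpha})$ holds with $\alpha:=\frac12\wedge(\mu-n-1)$.
\end{itemize}
\end{lemma}

\pf Let $V:=\partial^\nu u$ for a multi-index $\nu$ of length $n$, and put
$$
g_y:=\frac{\delta_yu}{|y|},\qquad Z_y:=(g_y,\nabla g_y,\dots,\nabla^{n-1}g_y),\qquad
X(x):=(x,u(x),\dots,\nabla^{n-1}u(x)).
$$
In both cases $Z_y$ is bounded uniformly in $y$, and $X$ is Lipschitz. By the chain rule,
$$
\partial^\nu[J(g_y)]=J'(g_y)\,\partial^\nu g_y+\Psi(Z_y),\qquad
\partial^\nu[F_r(x,u)]=\partial_tF_r(x,u)\,V+G_r(X).
$$
Here $\Psi$ and $G_r$ are polynomials in the derivatives of $g_y$ and $u$ of orders $1,\dots,n-1$.
Their coefficients are multiples of derivatives of $J$ and $F_r$ of order at most $n$. Hence, on
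the relevant bounded sets,
\begin{equation}\label{e:coeff}
\|J'\|_{\mu-n}+\|\Psi\|_{\mu-n}\le C,\qquad\|\partial_tF_r\|_{\mu-n}+\|G_r\|_{\mu-n}\le Cr^{-N}.
\end{equation}
The integrand in \eqref{e:split} equals $|y|J(g_y)j_r(y)$. Its derivatives in $x$ of order at most
$n$ are bounded by $C|y|^{\alpha-d}$. So we may differentiate under the integral sign, and we get
\begin{equation}\label{e:V}
\int_{\R^d}J'(g_y(x))\,\delta_yV(x)\,j_r(y)\,dy-c(x)V(x)=Q(x),
\end{equation}
where now
$$
c(x):=-\partial_tF_r(x,u(x))\ge c_0,\qquad
Q(x):=-G_r(X(x))-\int_{\R^d}|y|\,\Psi(Z_y(x))\,j_r(y)\,dy .
$$
The kernel $A(x,y):=J'(g_y(x))j_r(y)$ satisfies \eqref{e:adm}.

(i) Let $\sigma:=1\wedge(\mu-n)$. By \eqref{e:V}, $W:=\delta_zV$ solves \eqref{e:lin} pointwise with
$$
H(x)=\delta_zQ(x)+\delta_zc(x)\,V(x+z)-\int_{\R^d}\delta_z[J'(g_y)](x)\,\delta_yV(x+z)\,j_r(y)\,dy .
$$
By $(\mathrm P_{n+\alpha})$ we have $\Lip Z_y\le C|y|^{\alpha-1}$, and so
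$|y|\,|\delta_z[\Psi(Z_y)]|\le C|z|^\sigma|y|^\alpha$. Together with \eqref{e:coeff}, this bounds
the first two terms of $H$ by $Cr^{-N}|z|^\sigma$. The integrand in the third term is at most
$$
C|z|^\sigma(\Lip g_y)^\sigma|y|^{\alpha-d}\1_{\{|y|<r\}}.
$$
If $n\ge2$, then $\Lip g_y\le C$. If $n=1$, then $\sigma=\beta$, $\Lip g_y\le C|y|^{\alpha-1}$ and
$\alpha+(\alpha-1)\beta>0$. In either case the integral is at most $C|z|^\sigma$.
Lemma \ref{l:bump}(ii) gives $|\delta_zV|\le C|z|^\sigma$ in $B_R$, which proves
$(\mathrm P_{n+\sigma})$.

(ii) Now $\|X\|_2\le C$, $\|Z_y\|_1\le C$ and $\|Z_y\|_2\le C|y|^{-1}$. Applying \eqref{e:interp}
to $\nabla Z_y$ we get $\|Z_y\|_{1+\alpha}\le C|y|^{-\alpha}$. Since $1+\alpha\le\mu-n$,
\eqref{e:comp} and \eqref{e:coeff} give
$$
\|J'(g_y)\|_1\le C,\qquad\|J'(g_y)\|_{1+\alpha}+\|\Psi(Z_y)\|_{1+\alpha}\le C|y|^{-\alpha},\qquad
\|c\|_{1+\alpha}+\|Q\|_{1+\alpha}\le Cr^{-N}.
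$$
We apply $\delta_z^2$ to \eqref{e:V} and use the identity
$$
\delta_z^2(v_1v_2)(x)=v_1(x)\,\delta_z^2v_2(x)+2\,\delta_zv_1(x)\,\delta_zv_2(x+z)
+\delta_z^2v_1(x)\,v_2(x+2z).
$$
For $v_1=J'(g_y)$ and $v_2=\delta_yV$, the last two terms are bounded by
$C|z|^{1+\alpha}|y|^{1-\alpha}$, because
$$
|\delta_yV|\le C|y|,\qquad|\delta_z\delta_yV|\le C(|y|\wedge|z|)\le C|z|^\alpha|y|^{1-\alpha}.
$$
This bound is integrable against $j_r$. For $v_1=c$ and $v_2=V$, the last two terms are bounded by
$Cr^{-N}|z|^{1+\alpha}$, and so is $\delta_z^2Q$. Therefore $W:=\delta_z^2V$ solves \eqref{e:lin}
pointwise with $|H|\le Cr^{-N}|z|^{1+\alpha}$. Lemma \ref{l:bump}(ii) gives
$|\delta_z^2V|\le C|z|^{1+\alpha}$ in $B_R$. Since $R<1$ is arbitrary, Lemma \ref{l:second} yields
$(\mathrm P_{n+1+\alpha})$. \qed

{\bf Proof of Theorem \ref{thm1}}.
First let $D=B_2$ and assume \eqref{e:M} and \eqref{e:m}. If $\mu\le1$, the estimate is
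Lemma \ref{l:lip}. Let $\mu>1$. Lemma \ref{l:C1a} with $\beta/(1+\beta)<\alpha<\beta$ and
Lemma \ref{l:higher}(i) give $(\mathrm P_{\mu\wedge2})$. Suppose that $(\mathrm P_{n+1})$ holds for
an integer $n\ge1$ with $n+1<\mu$. Then part (ii) of Lemma \ref{l:higher}, followed by part (i) with
$n+1$ in place of $n$, gives $(\mathrm P_{\mu\wedge(n+2)})$. After finitely many steps we reach
$(\mathrm P_\mu)$, which contains the asserted estimate.

Now let $D$ be arbitrary. We may assume that $u$ is not constant in $\R^d$. If
$\overline{B(x_0,2\rho)}\subset D$, then $v(x):=u(x_0+\rho x)$ is a weak solution in $B_2$ with
right side $\rho^{sp}f(x_0+\rho x)$. By Theorem \ref{t:BLS}, it satisfies \eqref{e:M} for some $M$.
The function $t\mapsto\int|v-t|^{p-2}\varpi\,dz$ is continuous and positive, and it tends to
infinity as $|t|\to\infty$. So $v$ also satisfies \eqref{e:m} for some $m>0$. Hence
$u\in\sC^\mu(B(x_0,\rho/2))$. \qed

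\section{Example: Solutions of limited smoothness}\label{S:ex}

If $u$ takes a value $t_0$ on a set of positive measure, however far away, then the long jumps
contribute a multiple of $J(t_0-u(x))$ to the equation. This term limits the regularity of $u$
across the level set $\{u=t_0\}$.

\begin{thm}\label{t:sharp}
Assume \eqref{e:range}, and suppose that $p$ is not an even integer. There is a weak solution
$u:\R^d\to[0,1]$ of $(-\Delta_p)^su=0$ in $B_1$ such that $u\notin\sC^\theta_{loc}(B_1)$ for every
$\theta>p-1$.
\end{thm}

\pf Let $q_1,q_2,\dots$ be the rational numbers in $[0,1]$. Define $g:=0$ on $B_2$ and $g:=q_i$ on
$B_{i+2}\setminus B_{i+1}$. We minimize
$$
\iint_{\R^{2d}\setminus(B_1^c\times B_1^c)}|v(x)-v(z)|^p\,k(x-z)\,dx\,dz
$$
among the functions $v$ which equal $g$ outside $B_1$. The functional is finite at $g$, and it does
not increase when $v$ is truncated at $0$ and $1$. The compact embedding
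$W^{s,p}(B_1)\subset L^p(B_1)$ and Fatou's lemma give a minimizer $u$ with $0\le u\le1$. It is a
weak solution in $B_1$. By Theorem \ref{thm1} it is continuously differentiable there, and the
equation holds pointwise.

We claim that $u$ is not constant in $B_1$. If $u\equiv t$ in $B_1$, then
$\int_{|z|>1}J(g(z)-t)k(z-x)\,dz=0$ for all $x\in B_1$. But this integral is positive if $t=0$, and
it tends to $-\infty$ as $|x|\to1$ if $t>0$. This proves the claim. Consequently there are
$x_0\in B_1$, a unit vector $e$ and $r>0$ such that $t_0:=u(x_0)$ is rational,
$\overline{B(x_0,3r)}\subset B_1$, and $\partial_eu>0$ in $B(x_0,3r)$. In particular,
$\delta_yu(x_0)\ne0$ for almost every $y\in B_r$.

Suppose that $u\in\sC^\theta(B(x_0,3r))$, where we may assume $p-1<\theta<p$. Fix an integer
$l\ge p$. There is $a\in\R$ such that
$$
\Gamma:=\sum_{i=0}^l(-1)^{l-i}\binom liJ(a+i)\ne0 .
$$
Otherwise, by homogeneity, all differences of $J$ of order $l$ would vanish and $J$ would be a
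polynomial. This is not the case, since $p$ is not an even integer. For small $\tau>0$ put
$$
T_\tau\Phi:=\tau^{1-p}\sum_{i=0}^l(-1)^{l-i}\binom li\Phi\big(x_0+(a+i)\tau e\big).
$$
The functional $T_\tau$ vanishes on polynomials of degree less than $l$. So Taylor's formula gives
$|T_\tau\Phi|\le C\|\Phi\|_{p-1;B(x_0,r)}$, and it gives $T_\tau\Phi\to0$ as $\tau\to0$ whenever
$\Phi$ is of class $\sC^\theta$ near $x_0$. We apply $T_\tau$ to the identity
\begin{equation}\label{e:ex}
\int_{\R^d}J(\delta_yu(x))\,k_r(y)\,dy+\int_{\R^d}\Phi_z(x)\,dz=0,\qquad
\Phi_z(x):=J(u(z)-u(x))\,\bar k_r(z-x),
\end{equation}
and let $\tau\to0$. All norms below are taken on $B(x_0,r)$.

Let $|y|<r$ and $\eps:=1-(p-1)/\theta>0$. We have $\|\delta_yu\|_0\le C|y|$, so \eqref{e:interp}
gives $\|\delta_yu\|_{p-1}\le C|y|^\eps$. By \eqref{e:tame},
$$
\|J(\delta_yu)\|_{p-1}\le C|y|^{p-2+\eps},
$$
which is integrable against $k_r$. For almost every $y$ the function $J(\delta_yu)$ is of class
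$\sC^\theta$ near $x_0$, because $J$ is smooth away from zero. By dominated convergence, the
contribution of the first integral in \eqref{e:ex} tends to zero.

For the second integral, \eqref{e:comp} gives $\|\Phi_z\|_{p-1}\le C\varpi(z)$. If $u(z)\ne t_0$,
then $\Phi_z$ is of class $\sC^\theta$ near $x_0$, and $T_\tau\Phi_z\to0$. If $u(z)=t_0$, then the
homogeneity of $J$ gives
$T_\tau\Phi_z\to-\Gamma\,(\partial_eu(x_0))^{p-1}\,\bar k_r(z-x_0)$. By dominated convergence again,
$$
\Gamma\,(\partial_eu(x_0))^{p-1}\int_{\{u=t_0\}}\bar k_r(z-x_0)\,dz=0 .
$$
This is impossible, since $\{u=t_0\}$ contains one of the annuli $B_{i+2}\setminus B_{i+1}$. \qed

The second example identifies $sp/(p-2)$ as the threshold beyond which the size of the data alone
does not control the solution.

\begin{prop}\label{p:m}
If $\mu>sp/(p-2)$, the constant in Theorem \ref{thm1} cannot be chosen independent of $m$.
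\end{prop}

\pf Let $\varphi\in C_c^\infty(B_{1/2})$ with $\varphi\not\equiv0$. The functions
$\delta_y\varphi/(1\wedge|y|)$ are bounded in every $\sC^a(\R^d)$, uniformly in $y$. Hence
$\|J(\delta_y\varphi)\|_{\mu;\R^d}\le C(1\wedge|y|)^{p-1}$, and so
$\psi:=(-\Delta_p)^s\varphi\in\sC^\mu(\R^d)$. For $0<\ell\le1$ let
$$
u_\ell(x):=\ell^{\frac{sp+\mu}{p-1}}\varphi(x/\ell),\qquad f_\ell(x):=\ell^\mu\psi(x/\ell).
$$
Then $(-\Delta_p)^su_\ell=f_\ell$, and \eqref{e:M} holds with $M$ independent of $\ell$. On the other
hand, $\|u_\ell\|_{\mu;B_{1/2}}$ is at least a positive multiple of
$\ell^{(sp-\mu(p-2))/(p-1)}$, which tends to infinity as $\ell\to0$. \qed

\end{document}
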